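\documentclass{amsart}
\usepackage{mathtools, amssymb, mathrsfs, enumerate, hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{question*}{Question}

\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\cO{\mathscr{O}}
\newcommand\cG{\mathscr{G}}
\newcommand\cH{\mathscr{H}}
\newcommand\cX{\mathscr{X}}
\newcommand\cY{\mathscr{Y}}
\newcommand\cB{\mathscr{B}}
\newcommand\fm{\mathfrak{m}}
\renewcommand\H{\operatorname{H}}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\aut}{Aut}

\begin{document}

\title{The degree of irrationality of rationally connected varieties}
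\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rationally connected variety of dimension $n$ over a field of characteristic $0$ has a dominant rational map to $\PP^{n}$, defined over the base field, of degree at most $(n(n+1))^{n}$. In particular, it has a closed point of degree at most $(n(n+1))^{n}$. Non-explicit bounds were known as a consequence of the boundedness of Fano varieties; our argument needs neither this nor the minimal model program.

The same bound holds for the degree of a field of definition over the field of moduli. This applies, for instance, to every Fano variety.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a field $k$ of characteristic $0$, and let $X$ be a rationally connected variety of dimension $n$ over $k$. As conics show, $X$ need not have a rational point.

\begin{question*}
In terms of $n$ alone, how large can the smallest degree of a closed point of $X$ be?
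\end{question*}

Write $d(n)$ for the supremum of this smallest degree as $k$ and $X$ vary. The finiteness of $d(n)$ has so far rested on deep results in birational geometry, and we know of no explicit upper bound in the literature for any $n\ge 4$.

\subsection*{Degrees of irrationality}

A natural source of closed points is a map to projective space. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{n}_{k}$ defined over $k$. The fibres over general rational points consist of points of degree at most $\irr(X)$. This leads to a stronger question, which is of interest even for $k=\CC$.

\begin{question*}
Is there an explicit bound for $\irr(X)$ depending only on $n$?
\end{question*}

\subsection*{Known results}

In his survey on equations of low degree, J. Koll\'ar \cite[\S 4.6]{kollar-low} recorded a uniform bound of this kind for rationally connected threefolds, without making it explicit, and conjectured a similar result in every dimension.

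M. Pieropan \cite[\S 1.1]{pieropan} proved that $d(n)$ is finite for all $n$, and that
\[d(1)=2,\qquad d(2)=6,\qquad d(3)\le 144.\]
Her proof parallels that of the Jordan property by Yu. Prokhorov and C. Shramov \cite{prokhorov-shramov}: the minimal model program reduces the problem to terminal Fano varieties, which are bounded by C. Birkar's theorem \cite{birkar}. As she points out, making this effective depends on the classification of these varieties, which is not available in dimension $\ge 4$. The same method gives a non-explicit bound for the degree of irrationality, cf. \cite[Lemma 6.3]{complements}. Any such bound must grow with $n$, even over $\CC$, by work of N. Chen and D. Stapleton \cite{chen-stapleton}.

The analogous problem for zero-cycles is easy. If $X$ is smooth and projective, then $\chi(\cO_{X})=1$, so Riemann--Roch gives a zero-cycle whose degree is the Todd denominator $\prod_{p}p^{\lfloor n/(p-1)\rfloor}$. This cycle need not be effective, so it does not bound the degree of any point.

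\subsection*{New results}

We give explicit bounds for both questions in every dimension.

\begin{theorem}\label{theorem:irr}
Let $X$ be a rationally connected variety of dimension $n$ over $k$. Then
\[\irr(X)\le (n(n+1))^{n}.\]
\end{theorem}

\begin{theorem}\label{theorem:points}
On a rationally connected variety of dimension $n$ over $k$, the closed points of degree at most $(n(n+1))^{n}$ are Zariski dense. Moreover,
\[2^{n}\le d(n)\le (n(n+1))^{n}.\]
\end{theorem}

The lower bound is elementary. It shows that the upper bound is correct up to a factor $O(\log n)$ in the exponent; we do not know whether this factor is needed. For $n\le 3$, Pieropan's estimates for $d(n)$ are better than ours.

Since $k$ is arbitrary, we may take it to be a function field. Thus, if $X\dashrightarrow Y$ is a dominant rational map whose generic fibre is rationally connected of dimension $n$, there is a dominant rational map $X\dashrightarrow Y\times\PP^{n}$ over $Y$ of degree at most $(n(n+1))^{n}$.

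We can also describe $X$ itself, up to birational equivalence, by a triangular system of equations of explicitly bounded degree.

\begin{theorem}\label{theorem:tower}
Let $X$ be a rationally connected variety of dimension $n$ over $k$. There is a tower of fields
\[k=L_{0}\subset L_{1}\subset\dots\subset L_{s}=k(X)\]
in which $L_{i}$ is the function field of a geometrically integral hypersurface over $L_{i-1}$, of dimension $r_{i}\ge 1$ and degree $d_{i}\le(2nr_{i})^{r_{i}}$. In particular, $d_{1}\cdots d_{s}\le(2n^{2})^{n}$.
\end{theorem}

\subsection*{Uniruled varieties}

The upper bounds above follow by induction from a statement which only needs $X$ to be uniruled. It produces a rational fibration whose generic fibre has small degree.

\begin{theorem}\label{theorem:uniruled}
Let $X$ be a uniruled variety of dimension $n\ge 1$ over $k$. For each of the two properties below, there is a dominant rational map $X\dashrightarrow Y$ over $k$ whose generic fibre $F$ is a variety of dimension $r\ge 1$ over $k(Y)$ with that property.
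\begin{enumerate}[(i)]
\item The degree of irrationality of $F$ over $k(Y)$ is at most $(r(n+1))^{r}$.
\item $F$ is birational over $k(Y)$ to a hypersurface in $\PP^{r+1}$ of degree at most $(2nr)^{r}$.
\end{enumerate}
\end{theorem}

\subsection*{Fields of moduli}

Let $X$ be a variety over $\bar{k}$ with a structure $\xi$ in the sense of \cite[\S 5]{bresciani-vistoli}, such as a cycle, an endomorphism, or no structure at all. The \emph{field of moduli} $k_{\xi}$ is the fixed field of the Galois automorphisms which preserve the isomorphism class of $(X,\xi)$. It is contained in every field of definition.

Answering a question of J. Doyle and J. Silverman \cite{doyle-silverman}, G. Bresciani \cite{bresciani} proved that a structure on $\PP^{n}$ with finite automorphism group is defined over an extension of $k_{\xi}$ of degree bounded in terms of $n$. We obtain an explicit bound which holds for all rationally connected varieties and allows automorphism groups of positive dimension.

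\begin{theorem}\label{theorem:moduli}
Let $X$ be a rationally connected variety of dimension $n$ over $\bar{k}$, with a structure $\xi$ such that $\aut(X,\xi)$ is a group scheme of finite type. There is an extension $k'/k_{\xi}$ of degree at most $(n(n+1))^{n}$ over which $(X,\xi)$ has a model with a smooth rational point.
\end{theorem}

For example, this applies to every Fano variety with klt singularities: it is rationally connected \cite{zhang}, and its automorphism group is linear algebraic. In \S\ref{sect:moduli} we also give an explicit bound for lifting a point of a klt singularity to a resolution.

\subsection*{A remark about our techniques}

We do not try to bound any Fano variety. We use instead the classical method of iterating adjunction until it stops. On a uniruled variety it must stop, and at that moment we have a line bundle whose Seshadri constant at the generic point is at most $n+1$. Its volume may be huge, but then the curves responsible for the small Seshadri constant generate a fibration, and the volume of the fibres is small. We lose all control over the base of this fibration, except that it is rationally connected if $X$ is. This is all that the induction needs.

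The two ingredients have a long history. The link between Seshadri constants and adjoint bundles is due to J.-P. Demailly \cite{demailly}. That a small Seshadri constant forces a fibration is a theorem of M. Nakamaye \cite{nakamaye} for surfaces and of J.-M. Hwang and J. Keum \cite{hwang-keum} in general; see also \cite{ambro-ito}. It rests on the differentiation lemma of L. Ein, O. K\"uchle and R. Lazarsfeld \cite{ekl}. The propagation of multiplicities along chains of curves goes back to the work of A. Nadel \cite{nadel} and F. Campana \cite{campana} on Fano manifolds of Picard number $1$. We need these tools over a non-closed field and with an explicit degree bound, so we prove the versions that we use. Our contribution is to combine them with the termination of adjunction.

\subsection*{Notations and conventions}

All fields have characteristic $0$. A \emph{variety} is a geometrically integral, separated scheme of finite type over a field. It is \emph{rationally connected}, resp. \emph{uniruled}, if a smooth projective model of it is so over an algebraic closure. A rationally connected variety of positive dimension is uniruled, and a variety dominated by a rationally connected one is rationally connected \cite[Chapter IV]{kollar-book}. We set $0^{0}=1$.

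A line bundle on a projective variety is \emph{generically finite}, resp. \emph{birational}, if its global sections define a rational map which is generically finite, resp. birational, onto its image. These properties are insensitive to extension of the base field. We keep the same symbol for a line bundle and for its restrictions and base changes.

\section{The two main steps}\label{sect:steps}

Let $X$ be a projective variety of dimension $n\ge 1$ over $k$, with function field $K$, and let $M$ be a nef line bundle on $X$. The generic point of $X$ defines a smooth rational point $\eta$ of $X_{K}$. We write
\[\epsilon(M)=\inf_{C}\frac{(M\cdot C)}{\mult_{\eta}C}\]
for the Seshadri constant of $M$ at this point. Here $C$ runs over the integral curves in $X_{\bar{K}}$ through $\eta$.

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. An $\Omega$-point of an integral $k$-scheme of finite type is \emph{generic} if it lies over the generic point. Such a point is the same as a $k$-embedding of the function field in $\Omega$, so $\aut(\Omega/k)$ permutes the generic points transitively.

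\subsection{Finding a line bundle with small Seshadri constant}

The first step is the only one which uses rational curves. We prove it in \S\ref{sect:adjunction}.

\begin{proposition}\label{proposition:adjunction}
Let $X$ be a uniruled variety of dimension $n\ge 1$ over $k$. For each of the two properties below, there is a smooth projective variety $X'$, birational to $X$ over $k$, with a globally generated line bundle $M$ having that property.
\begin{enumerate}[(i)]
\item $M$ is generically finite and $\epsilon(M)\le n+1$.
\item $M$ is birational and $\epsilon(M)\le 2n$.
\end{enumerate}
\end{proposition}

\subsection{Finding a fibration with fibres of small degree}

A bound on $\epsilon(M)$ does not bound $(M^{n})$. For instance, $\cO(1,a)$ on $\PP^{1}\times\PP^{1}$ has Seshadri constant $1$ and self-intersection $2a$. The second step says that such behaviour is always explained by a fibration.

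It is convenient to describe fibrations by fields. Let $k\subset L\subset K$ be an intermediate field which is algebraically closed in $K$. The generic point of $X$ and the inclusion $L\subset K$ define a morphism $\spec K\to X_{L}$. Let $F_{L}\subset X_{L}$ be the closure of its image. This is a projective variety over $L$ with function field $K$. If $Y$ is a variety over $k$ with function field $L$, then $F_{L}$ is a model of the generic fibre of $X\dashrightarrow Y$.

\begin{proposition}\label{proposition:fibration}
Let $X$ be a projective variety of dimension $n\ge 1$ over $k$ with function field $K$. Let $M$ be a nef line bundle on $X$, and $\lambda>\epsilon(M)$ a rational number. There is an intermediate field $k\subset L\subset K$, algebraically closed in $K$, such that $r=\dim F_{L}\ge 1$ and
\[(M^{r}\cdot F_{L})\le (r\lambda)^{r}.\]
\end{proposition}

This is a form of the theorem of Hwang and Keum \cite{hwang-keum}. We prove it in \S\ref{sect:chains}.

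\section{Adjunction}\label{sect:adjunction}

The following lemma is well known, see \cite{demailly} and \cite[\S 5.1]{lazarsfeld}. We use the Kawamata--Viehweg theorem: if $N$ is a nef and big line bundle on a smooth projective variety $V$, then $\H^{i}(V,\omega_{V}\otimes N)=0$ for $i>0$ \cite[Theorem 4.3.1]{lazarsfeld}.

\begin{lemma}\label{lemma:adjoint}
Let $X$ be a smooth projective variety of dimension $n\ge 1$, and $M$ a nef and big line bundle on $X$.
\begin{enumerate}[(i)]
\item If $\epsilon(M)>n+1$, then $\omega_{X}\otimes M$ is generically finite.
\item If $\epsilon(M)>2n$, then $\omega_{X}\otimes M$ is birational.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in X(\Omega)$ be generic, and let $\mu\colon\tilde{X}\to X_{\Omega}$ be its blow-up, with exceptional divisor $E_{x}$. The class $\mu^{*}M-tE_{x}$ is nef for $0\le t\le\epsilon(M)$: this holds over $\bar{K}$ by \cite[Proposition 5.1.5]{lazarsfeld}, and nefness is preserved by field extension. For $0\le t<\epsilon(M)$ the class is also big, being the sum of a nef class and a positive multiple of $\mu^{*}M$.

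(i) The line bundle $N=\mu^{*}M(-(n+1)E_{x})$ is nef and big, and
\[\omega_{\tilde{X}}\otimes N=\mu^{*}(\omega_{X}\otimes M)(-2E_{x}).\]
By vanishing and the Leray spectral sequence, $\H^{1}(X_{\Omega},\omega_{X}\otimes M\otimes\mathscr{I}_{x}^{2})=0$. Hence the sections of $\omega_{X}\otimes M$ generate $1$-jets at $x$. The map they define is regular and unramified at $x$, so it is generically finite.

(ii) Since $2n\ge n+1$, the map is generically finite by (i). Suppose that it is not birational. Then there are two distinct $k$-embeddings $k(X)\to\Omega$ which agree on the function field of the image. They give distinct generic points $x,y\in X(\Omega)$ with the same image.

Now let $\mu$ be the blow-up of both points. The class of $N=\mu^{*}M(-nE_{x}-nE_{y})$ is the average of $\mu^{*}M-2nE_{x}$ and $\mu^{*}M-2nE_{y}$, so it is nef and big. As before, we obtain $\H^{1}(X_{\Omega},\omega_{X}\otimes M\otimes\mathscr{I}_{x}\mathscr{I}_{y})=0$. Thus $\omega_{X}\otimes M$ separates $x$ and $y$, a contradiction.
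\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:adjunction}]
Since $X$ is uniruled, there are a variety $B$ of dimension $n-1$ over $\bar{k}$ and a dominant rational map $\PP^{1}\times B\dashrightarrow X_{\bar{k}}$. Put $\Lambda=\bar{k}(B)$. We get a separable algebraic extension $k(X)\subset\Lambda(t)$, which we fix.

For every smooth projective model $X'$ of $k(X)/k$, this extension defines a morphism $g\colon\PP^{1}_{\Lambda}\to X'$ which sends the generic point to the generic point. These morphisms are compatible with birational morphisms between models. For a line bundle $N$ on $X'$, set
\[h(N)=\deg g^{*}N.\]
Then $h(\cO(D))\ge 0$ for every effective divisor $D$, because the image of $g$ is not contained in $D$. Moreover, pull-back of $n$-forms gives a map
\[g^{*}\omega_{X'}\longrightarrow\Omega^{n}_{\PP^{1}_{\Lambda}/k}\simeq\Omega^{1}_{\PP^{1}_{\Lambda}/\Lambda}\otimes_{\Lambda}\Omega^{n-1}_{\Lambda/k}\simeq\cO(-2),\]
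which is non-zero by separability. Hence $h(\omega_{X'})\le -2$.

Consider all pairs $(X',M)$ over $k$, where $X'$ is a smooth projective model and $M$ is globally generated and generically finite. Such pairs exist, since we may take $M$ very ample. Choose one for which the non-negative integer $h(M)$ is minimal. Note that $M$ is nef and big.

Suppose that $\epsilon(M)>n+1$. Then $\omega_{X'}\otimes M$ is generically finite by Lemma~\ref{lemma:adjoint}(i). Resolving its base ideal over $k$, we find a smooth projective model $\pi\colon X''\to X'$ and a decomposition
\[\pi^{*}(\omega_{X'}\otimes M)\simeq M'\otimes\cO(D),\]
where $D$ is effective and $M'$ is generated by the sections coming from $\omega_{X'}\otimes M$. So $M'$ is globally generated and generically finite, while
\[h(M')\le h(\omega_{X'})+h(M)\le h(M)-2.\]
This contradicts minimality, and proves (i).

For (ii), minimize $h(M)$ among pairs with $M$ globally generated and birational, and apply Lemma~\ref{lemma:adjoint}(ii) in the same way.
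\end{proof}

\section{Chains of curves}\label{sect:chains}

This section proves Proposition~\ref{proposition:fibration}, by induction on $n$ and for all base fields at once. We keep the notation of the statement. In particular, $X$ may be singular.

\subsection{Correspondences}

By a \emph{correspondence} we mean an integral closed subscheme $T\subset X\times_{k}X$ which contains the diagonal $\Delta$. Both projections $T\to X$ are surjective. Write $T_{\eta}\subset X_{K}$ for the generic fibre of the first projection, and $T_{x}\subset X_{\Omega}$ for the fibre over $x\in X(\Omega)$.

Assume that $x$ is generic. Then $T_{x}$ is the base change of the integral scheme $T_{\eta}$ along the embedding $x\colon K\to\Omega$. This has the following consequences.
\begin{enumerate}[(a)]
\item $T_{x}$ is reduced of pure dimension $\dim T-n$, and its number of irreducible components does not depend on $x$.
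\item The components of $T_{x}$ are conjugate over $k(x)$. Since one of them contains $x$, all of them do.
\item The points $y$ such that $(x,y)$ is generic in $T$ are dense in $T_{x}$. Each such $y$ is generic in $X$, and it lies on only one component of $T_{x}$, because $T_{\eta}$ is generically smooth over $K$.
\end{enumerate}

Since $\epsilon(M)<\lambda$, there is an integral curve in $X_{\bar{K}}$ through $\eta$ whose degree is less than $\lambda$ times its multiplicity at $\eta$. Let $Z$ be the closure of its image in $X\times_{k}X$. This is a correspondence of dimension $n+1$. By conjugation, for every generic $y\in X(\Omega)$ and every component $C$ of $Z_{y}$, we have $y\in C$ and
\begin{equation}\label{eq:curve}
(M\cdot C)<\lambda\mult_{y}C.
\end{equation}

We say that a correspondence $T$ is \emph{saturated} if $Z_{y}\subset T_{x}$ whenever $(x,y)$ is generic in $T$. We say that a correspondence $T'$ \emph{follows} $T$ if there are $x,y,z\in X(\Omega)$ such that
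\[(x,y)\text{ is generic in }T,\qquad z\in Z_{y},\qquad (x,z)\text{ is generic in }T'.\]

\begin{lemma}\label{lemma:grow}
If $T$ is not saturated, there is a correspondence $T'\supsetneq T$ which follows $T$.
\end{lemma}

\begin{proof}
Choose $(x,y)$ generic in $T$ and a component $C$ of $Z_{y}$ not contained in $T_{x}$. Let $k'$ be the algebraic closure of $k(x,y)$ in $\Omega$. The curve $C$ is defined over $k'$. Choose a point $z\in C$ which is not defined over $k'$. Then every closed subset of $X_{\Omega}$ which is defined over $k'$ and contains $z$ contains $C$. In particular, $z\notin T_{x}$.

Let $T'\subset X\times_{k}X$ be the integral closed subscheme in which $(x,z)$ is generic. Then $T'\neq T$. The fibre $T'_{x}$ is defined over $k'$ and contains $z$, so it contains $C$, and hence $y$. As $(x,y)$ is generic in $T$, we get $T\subset T'$. Thus $T'$ is a correspondence, and it follows $T$.
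\end{proof}

The diagonal is not saturated, and dimensions of correspondences lie between $n$ and $2n$. So we obtain a chain
\begin{equation}\label{eq:chain}
\Delta=T^{0}\subsetneq T^{1}\subsetneq\dots\subsetneq T^{\ell}=T,\qquad 1\le\ell\le n,
\end{equation}
in which $T^{j+1}$ follows $T^{j}$ and $T$ is saturated. Put $e=\dim T-n$, so that $1\le e\le n$.

\subsection{The saturated correspondence is a fibration}

\begin{lemma}\label{lemma:saturated}
Let $(x,y)\in T(\Omega)$, and assume only that $y$ is generic in $X$. Then $Z_{y}\subset T_{x}$ and $T_{y}\subset T_{x}$.
\end{lemma}

\begin{proof}
Let $U\subset X$ be a dense open subset over which the first projection $Z\to X$ is flat. Consider the fibre product
\[P=\{(u,v,w):\ (u,v)\in T,\ v\in U,\ (v,w)\in Z\}.\]
It is flat over $T$, so the generic points of its components lie over the generic point of $T$. Since $T$ is saturated, the morphism $(u,v,w)\mapsto(u,w)$ sends these points into $T$. Since $T$ is closed, it sends all of $P$ into $T$. As $y\in U$, this proves the first inclusion.

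We now show that $T^{j}_{y}\subset T_{x}$ by induction on $j$. The case $j=0$ is the hypothesis. Let $w$ be such that $(y,w)$ is generic in $T^{j+1}$. Recall that $T^{j+1}$ follows $T^{j}$, and that $\aut(\Omega/k)$ is transitive on the generic points of $T^{j+1}$. Hence there is a point $v$ such that $(y,v)$ is generic in $T^{j}$ and $w\in Z_{v}$.

By induction, $(x,v)\in T(\Omega)$, and $v$ is generic in $X$ by (c). The first inclusion, applied to $(x,v)$, gives $w\in T_{x}$. Such points $w$ are dense in $T^{j+1}_{y}$, so $T^{j+1}_{y}\subset T_{x}$. Taking $j=\ell$ gives the second inclusion.
\end{proof}

\begin{lemma}\label{lemma:field}
There is an intermediate field $k\subset L\subset K$, algebraically closed in $K$, such that $\dim F_{L}=e$ and $\epsilon(M|_{F_{L}})<\lambda$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be generic in $T$. We have $T_{y}\subset T_{x}$ by Lemma~\ref{lemma:saturated}. By (a), both are reduced of pure dimension $e$ with the same number of components, so $T_{y}=T_{x}$. Every component of $T_{y}$ contains $y$ by (b), and only one component of $T_{x}$ does by (c). Hence $T_{x}$ is irreducible, and $T_{\eta}$ is geometrically integral.

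The subscheme $T_{\eta}\subset X_{K}$ defines a $K$-point of the Hilbert scheme of $X$ over $k$. Let $L\subset K$ be the residue field of its image, and let $F\subset X_{L}$ be the corresponding subscheme. Then $F\times_{L}K=T_{\eta}$. So $F$ is a variety of dimension $e$ over $L$, and $\eta\in F(K)$.

The equality $T_{x}=T_{y}$ means that the embeddings $x,y\colon K\to\Omega$ agree on $L$. We use their common restriction to view $\Omega$ as an extension of $L$. Then $x$ and $y$ are points of $F(\Omega)$ obtained from $\eta$ by $L$-embeddings of $K$, so $x$, $y$ and $\eta$ lie over the same point of $F$. Since $y$ has transcendence degree $e$ over $k(x)\supset L$, this is the generic point of $F$.

It follows that the function field of $F$ is $K$. As $F$ is geometrically integral, $L$ is algebraically closed in $K$, and $F=F_{L}$.

Finally, Lemma~\ref{lemma:saturated} applied to $(x,x)$ gives $Z_{\eta}\subset T_{\eta}=F\times_{L}K$. The rational point of $F\times_{L}K$ defined by the generic point of $F$ is $\eta$. Hence $\epsilon(M|_{F})<\lambda$ by \eqref{eq:curve}.
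\end{proof}

Suppose that $e<n$. We apply the induction hypothesis to the variety $F_{L}$ over $L$, and obtain a field $L\subset L'\subset K$. The closure of $\spec K$ in $F_{L}\times_{L}L'$ is also its closure in $X_{L'}$. So $L'$ satisfies the conclusion of Proposition~\ref{proposition:fibration} for $X$.

\subsection{The case $e=n$}

We now have $T=X\times_{k}X$. We show that $(M^{n})\le(n\lambda)^{n}$, so that Proposition~\ref{proposition:fibration} holds with $L=k$. Choose $m>0$ such that $b=m\lambda$ is an integer, and set
\[W=K\otimes_{k}\H^{0}(X,M^{\otimes m})=\H^{0}(X_{K},M^{\otimes m}).\]

The generic point of a correspondence $S$ lies over the generic point of both factors. So the local ring of $X\times_{k}X$ at this point is a regular local ring of $X_{K}$. For $s\in W$, write $\ord_{S}(s)$ for the order of $s$ in this ring. In particular, $\ord_{X\times X}(s)\ge 1$ means that $s=0$.

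The $k$-derivations of $K$ act on $W$ through the first factor. By Lemma~\ref{lemma:derivative}, a derivation lowers $\ord_{S}$ by at most $1$, and for every integer $a\ge 0$ we have
\begin{equation}\label{eq:derivative}
\ord_{S}(s)\ge a+1\iff\ord_{S}(\partial_{1}\cdots\partial_{i}s)\ge 1\text{ for all }0\le i\le a\text{ and all }\partial_{1},\dots,\partial_{i}.
\end{equation}

\begin{lemma}\label{lemma:step}
Assume that $S'$ follows $S$. Let $s\in W$, and let $a\ge 0$ be an integer. If $\ord_{S}(s)\ge a+b$, then $\ord_{S'}(s)\ge a+1$.
\end{lemma}

\begin{proof}
Assume first that $a=0$. Take $(x,y)$ generic in $S$ and $z\in Z_{y}$ with $(x,z)$ generic in $S'$. Base change along $x\colon K\to\Omega$ turns $s$ into a section $s_{x}$ of $M^{\otimes m}$ on $X_{\Omega}$. Since $y$ lies over the generic point of $S$, this section vanishes to order at least $b$ at $y$.

Let $C$ be a component of $Z_{y}$ containing $z$. If $s_{x}$ did not vanish identically on $C$, we would have
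\[m(M\cdot C)\ge b\mult_{y}C=m\lambda\mult_{y}C,\]
contradicting \eqref{eq:curve}. Hence $s_{x}(z)=0$, that is, $\ord_{S'}(s)\ge 1$.

Now let $a$ be arbitrary. For $i\le a$, every derivative $\partial_{1}\cdots\partial_{i}s$ has order at least $b$ along $S$. By the first case, it has order at least $1$ along $S'$. We conclude by \eqref{eq:derivative}.
\end{proof}

Let $s\in W$ satisfy $\ord_{\Delta}(s)\ge nb$. Applying Lemma~\ref{lemma:step} along the chain \eqref{eq:chain} gives $\ord_{T^{j}}(s)\ge(n-j)b+1$ for $1\le j\le\ell$. As $\ell\le n$ and $T^{\ell}=X\times_{k}X$, we get $s=0$.

The order along $\Delta$ is the order at the smooth rational point $\eta$ of $X_{K}$. Hence $W$ injects into the space of jets of order less than $nb$ at $\eta$, and
\[h^{0}(X,M^{\otimes m})=\dim_{K}W\le\binom{nm\lambda+n-1}{n}=\frac{(n\lambda)^{n}}{n!}m^{n}+O(m^{n-1}).\]
On the other hand, since $M$ is nef, we have $h^{0}(X,M^{\otimes m})=(M^{n})m^{n}/n!+O(m^{n-1})$ by \cite[Corollary 1.4.41]{lazarsfeld}. Letting $m$ grow, we obtain $(M^{n})\le(n\lambda)^{n}$. Proposition~\ref{proposition:fibration} is proved.

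\section{Rationally connected varieties}

\begin{proof}[Proof of Theorem~\ref{theorem:uniruled}]
Put $c=n+1$ in case (i) and $c=2n$ in case (ii). By Proposition~\ref{proposition:adjunction}, we may assume that $X$ is smooth and projective and carries a globally generated line bundle $M$ with $\epsilon(M)\le c$. This bundle is generically finite in case (i), and birational in case (ii).

Choose a rational number $\lambda>c$ such that $(r\lambda)^{r}<(rc)^{r}+1$ for $r=1,\dots,n$. Let $L\subset K=k(X)$ be given by Proposition~\ref{proposition:fibration}. It is finitely generated over $k$, and $k$ is algebraically closed in it, so $L=k(Y)$ for a variety $Y$ over $k$. Write $F=F_{L}$ and $r=\dim F$. The number $\delta=(M^{r}\cdot F)$ is an integer, so $\delta\le(rc)^{r}$.

The sections of $M$ on $X$ define a morphism $\varphi\colon F\to\PP^{N}_{L}$; let $F'$ be its image. If $K_{0}\subset K$ is the field generated over $k$ by the ratios of these sections, the function field of $F'$ is $LK_{0}$. Since $K/K_{0}$ is finite, $\varphi$ is generically finite onto $F'$, and
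\[\delta=[K:LK_{0}]\cdot\deg F'.\]

The field $L$ is infinite, so we can choose general linear projections over $L$. A general projection $F'\to\PP^{r}_{L}$ is finite of degree $\deg F'$. Composing it with $\varphi$ gives a map $F\to\PP^{r}_{L}$ of degree $\delta$, which proves (i).

In case (ii) we have $K_{0}=K$, so $F$ is birational to $F'$ and $\deg F'=\delta$. We may assume that $N\ge r+1$, by adding a zero coordinate if needed. A general projection to $\PP^{r+1}_{L}$ then maps $F'$ birationally onto a hypersurface of degree $\delta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theorem:irr} and \ref{theorem:tower}]
We argue by induction on $n$, the case $n=0$ being trivial. For $n\ge 1$, take $X\dashrightarrow Y$ as in Theorem~\ref{theorem:uniruled}(i), and put $L=k(Y)$. There are $t_{1},\dots,t_{r}\in k(X)$, algebraically independent over $L$, such that
\[[k(X):L(t_{1},\dots,t_{r})]\le(r(n+1))^{r}\le(n(n+1))^{r}.\]
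The variety $Y$ is rationally connected of dimension $n-r$. By induction, there is a transcendence basis $u_{1},\dots,u_{n-r}$ of $L/k$ such that
\[[L:k(u_{1},\dots,u_{n-r})]\le(n(n+1))^{n-r}.\]
Adjoining the variables $t_{i}$ to both fields does not change this degree. Hence $k(X)$ has degree at most $(n(n+1))^{n}$ over $k(u_{1},\dots,u_{n-r},t_{1},\dots,t_{r})$. This is Theorem~\ref{theorem:irr}.

For Theorem~\ref{theorem:tower}, take $Y$ as in Theorem~\ref{theorem:uniruled}(ii), and add the extension $k(Y)\subset k(X)$ on top of the tower given by induction for $Y$. The bound on the product of the degrees holds because $\sum r_{i}=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:points}]
Let $U\subset X$ be a non-empty open subset. After shrinking $U$, Theorem~\ref{theorem:irr} gives a finite surjective \'etale morphism of degree at most $(n(n+1))^{n}$ from $U$ to an open subset of $\PP^{n}_{k}$. This open subset has a rational point, since $k$ is infinite. Any point in the fibre over it has degree at most $(n(n+1))^{n}$.

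For the lower bound, take $k=\CC(a_{1},b_{1},\dots,a_{n},b_{n})$, and let $X$ be the product of the conics attached to the quaternion algebras $(a_{i},b_{i})$. The tensor product $A$ of these algebras is a central localization of a skew Laurent polynomial ring over $\CC$. So $A$ is a domain, and hence a division algebra of degree $2^{n}$. The residue field of any closed point of $X$ splits $A$, so its degree is a multiple of $2^{n}$.
\end{proof}

\section{Fields of moduli and singularities}\label{sect:moduli}

We deduce Theorem~\ref{theorem:moduli} by finding a point on a twisted form of a quotient of $X$. This method is due to P. D\`ebes and M. Emsalem \cite{debes-emsalem} for curves, and to G. Bresciani and A. Vistoli \cite{bresciani-vistoli} in higher dimension.

We use the following facts from \cite[\S 3.1, \S 5.1]{bresciani-vistoli}. Assume that $G=\aut(X,\xi)$ is of finite type; it acts faithfully on $X$ by the definition of a structure. The twisted forms of $(X,\xi)$ make up an algebraic gerbe $\cG$ over $k_{\xi}$. This gerbe carries a universal family $\cX\to\cG$, whose base change to $\bar{k}$ is $[X/G]\to\cB G$. For an extension $k'/k_{\xi}$, a $k'$-point of $\cX$ is a model of $(X,\xi)$ over $k'$ together with a rational point.

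We also need a theorem of T. A. Springer \cite[Theorem 3.4]{springer}; see \cite[Theorem 4.14]{izquierdo-lucchini} and its use there for the translation to gerbes. It says that a gerbe over a perfect field, whose geometric automorphism group is a smooth algebraic group, receives a faithful morphism from a finite \'etale gerbe over the same field.

\begin{proof}[Proof of Theorem~\ref{theorem:moduli}]
We may assume that $k=k_{\xi}$. The group $G$ is smooth, because the characteristic is $0$. Choose a faithful morphism $\cH\to\cG$ from a finite \'etale gerbe over $k$. Over $\bar{k}$, it becomes $\cB H\to\cB G$ for a finite subgroup $H\subset G$.

The fibre product $\cY=\cX\times_{\cG}\cH$ is a Deligne--Mumford stack of finite type over $k$, with $\cY_{\bar{k}}=[X/H]$. Since $H$ is finite and acts faithfully, it acts freely on a dense open subset of $X$. Hence the smooth points of $\cY$ with trivial stabilizer form a dense open substack which is an algebraic space. This contains a dense open affine scheme $U$.

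The scheme $U_{\bar{k}}$ is birational to $X/H$, so $U$ is a rationally connected variety of dimension $n$ over $k$. By Theorem~\ref{theorem:points}, it has a closed point whose residue field $k'$ has degree at most $(n(n+1))^{n}$. The composition $\spec k'\to U\to\cX$ gives the required model and its smooth rational point.
\end{proof}

For quotient singularities, Bresciani \cite[Theorem 2]{bresciani} bounded, in terms of the dimension, the degree of an extension over which a rational point lifts to a resolution. We get an explicit bound for all klt singularities.

\begin{corollary}
Let $(X,\Delta)$ be a klt pair of dimension $n\ge 1$ over $k$, with $\Delta$ effective, and let $\pi\colon\tilde{X}\to X$ be a resolution of singularities. For every $x\in X(k)$, the fibre $\pi^{-1}(x)$ has a closed point of degree at most $(n(n-1))^{n-1}$.
\end{corollary}

\begin{proof}
Under these hypotheses, A. Hogadi and C. Xu proved that $\pi^{-1}(x)$ contains a rationally connected subvariety defined over $k$ \cite[Theorem 1.3]{hogadi-xu}. Its dimension is at most $n-1$, and we apply Theorem~\ref{theorem:points} to it.
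\end{proof}

\appendix

\section{The differentiation lemma}

For completeness, we prove the form of \cite[Proposition 2.3]{ekl} used in \S\ref{sect:chains}. Let $X$ be a projective variety over $k$ with function field $K$, and let $N$ be a line bundle on $X$. Let $S\subset X\times_{k}X$ be an integral closed subscheme dominating both factors. We view $K\otimes_{k}\H^{0}(X,N)$ as a space of rational sections of the pull-back of $N$ from the second factor.

\begin{lemma}\label{lemma:derivative}
Let $s\in K\otimes_{k}\H^{0}(X,N)$ be non-zero, and put $c=\ord_{S}(s)$. For every $k$-derivation $\partial$ of $K$, we have $\ord_{S}(\partial s)\ge c-1$. If $c\ge 1$, equality holds for some $\partial$.

Consequently, $c$ is the least number of derivations one has to apply to $s$ to obtain a section which does not vanish on $S$.
\end{lemma}

\begin{proof}
Let $K_{1}$ and $K_{2}$ be the function fields of the two factors. The local ring $(R,\fm,\kappa)$ of $X\times_{k}X$ at the generic point of $S$ is regular, and is a localization of $K_{1}\otimes_{k}K_{2}$. Trivializing $N$ at the generic point of the second factor, we view $s$ as an element of $R$. The action of $\partial$ on $s$ is given by the extension of $\partial\otimes 1$ to $R$. The inequality then follows from the Leibniz rule.

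The derivations $\partial\otimes 1$ generate the dual of the free module $\Omega^{1}_{R/K_{2}}=\Omega^{1}_{K_{1}/k}\otimes_{K_{1}}R$. The extension $\kappa/K_{2}$ is finitely generated and separable, so the conormal map
\[\fm/\fm^{2}\longrightarrow\Omega^{1}_{R/K_{2}}\otimes_{R}\kappa\]
is injective \cite[Theorem 25.2]{matsumura}. Hence the linear forms $v_{\partial}\colon\fm/\fm^{2}\to\kappa$ induced by these derivations span the dual of $\fm/\fm^{2}$.

Assume that $c\ge 1$, and let $P\in\fm^{c}/\fm^{c+1}=\operatorname{Sym}^{c}(\fm/\fm^{2})$ be the initial form of $s$. The class of $\partial s$ in $\fm^{c-1}/\fm^{c}$ is the derivative of the polynomial $P$ in the direction $v_{\partial}$. In characteristic $0$, a non-zero form of positive degree has a non-zero directional derivative. As the $v_{\partial}$ span all directions, this class is non-zero for some $\partial$. The last assertion follows by induction on $c$.
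\end{proof}

\end{document}
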